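# The pinning threshold for threshold dynamics on random point clouds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Threshold dynamics (the MBO scheme) on a graph gets stuck when its time step is too small. We locate this pinning transition for $N$ random points on the $d$-torus. For Gaussian weights, and more generally for smooth radial weights, the critical time step is $N^{-4/7+o(1)}$ if $d=2$ and $N^{-2/(d+1)+o(1)}$ if $d\ge3$. Above it the scheme follows mean curvature flow, and below it the scheme freezes for all time. For the version based on the graph heat semigroup we prove convergence in the range conjectured by Laux and Lelmi, and beyond it, on the flat torus with at least polylogarithmic degrees.

## 1. The problem and the results

Let $X$ be a Poisson process of intensity $N$ on $\mathbb T^d$, $d\ge2$. Given symmetric weights $w_{xy}\ge0$, define for $S\subset X$
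$$V_S(x)=\sum_{y\in S}w_{xy}-\sum_{y\notin S}w_{xy},\qquad T(S)=\{V_S\ge0\}.$$
Iterating $T$ is threshold dynamics, or weighted majority dynamics. The weighted median
$$Mg(x)=\max\{c:x\in T(\{g\ge c\})\}$$
applies $T$ to all level sets of $g$ at once.

The scheme **freezes** if, for every continuous $g$,
$$N^{-1}\sum_{x\in X}\sup_{k\ge0}|M^kg(x)-g(x)|\to0\quad\text{in probability}.$$
It **follows mean curvature flow with time step $\tau$** if, for every continuous $g$ and every $t_0$,
$$\max_{x\in X,\ k\tau\le t_0}|M^kg(x)-u(x,k\tau)|\to0\quad\text{in probability},$$
where $u$ is the viscosity solution of $u_t=|\nabla u|\operatorname{div}(\nabla u/|\nabla u|)$ with $u(\cdot,0)=g$. The pinning problem asks where one behaviour gives way to the other.

### Previous results

Write $r$ for the interaction range of the graph.

- Van Gennip, Guillen, Osting and Bertozzi [8] proved that graph MBO is pinned for sufficiently small time steps.
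- Misiats and Yip [13] located the transition on the square lattice, where it occurs at time steps comparable to the mesh size.
- Laux and Lelmi [11] proved convergence of the heat-semigroup scheme on random geometric graphs for time steps $h\gg(\log N)^{-a}$. They conjectured convergence whenever $r=o(h)$, and expected this scaling to be critical.
- Laux and Ullrich [12] proved that median filters on balls and annuli converge for Lipschitz data when $r\gg N^{-1/(d+2)}\log N$. This allows time steps down to about $N^{-2/(d+2)}$, where the sampling noise in one step is as large as the curvature. They do not consider pinning.

I know of no matching upper and lower bounds on random clouds.

### New results

Put $\alpha=7/2$ if $d=2$ and $\alpha=d+1$ if $d\ge3$.

**Theorem 1.** Let $\eta\ge0$ be a radial Schwartz function with $\eta(0)>0$. Let $r=r_N\to0$ and $w_{xy}=\eta((x-y)/r)$, including $x=y$.

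(a) If $Nr^{\alpha}\to0$, the scheme freezes.

(b) If $Nr^{\alpha+\delta}\ge1$ for some fixed $\delta>0$, the scheme follows mean curvature flow with time step $\mu r^2$, where
$$\mu=\frac{\int_{\mathbb R^{d-1}}y_1^2\,\eta(y,0)\,dy}{2\int_{\mathbb R^{d-1}}\eta(y,0)\,dy}.$$

For the second theorem, let $\eta\ge0$ be bounded, radially nonincreasing, supported in the unit ball, and of integral one. Put $W_{xy}=\eta((x-y)/r)1_{x\ne y}$, $\deg x=\sum_yW_{xy}$ and $Q_{xy}=W_{xy}/\deg x$. The scheme of [11] is
$$T(S)=\{H1_S\ge1/2\},\qquad H=e^{(h/r^2)(Q-I)}.$$
It corresponds to the symmetric weights $w_{xy}=(\deg x)H_{xy}$.

**Theorem 2.** There is $C_d$ such that the following holds. Suppose $r,h\to0$ and $Nr^d\ge(\log N)^{3C_d}$.

(a) If $\sqrt h\,e^{h/r^2}\to0$, the heat-semigroup scheme freezes.

(b) If $\sqrt h\,e^{h/r^2}\to\infty$ and $h\ge r(Nr^d)^{-1/2}(\log N)^{C_d}$, it follows mean curvature flow with time step $\mu'h$, where $\mu'=\frac12\int x_1^2\eta$.

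Part (b) covers every $h\ge r/\log(1/r)$. So in this setting the conjectured convergence holds, but the scaling $h\asymp r$ is not critical. If also $Nr^{d+2}\ge(\log N)^{2C_d}$, the two parts match and the transition is at $h=(1+o(1))r^2\log(1/r)$.

**Scope.** Theorem 1 determines the exponent, not the critical window, and does not cover discontinuous kernels. For $d\ge3$ its part (a) uses the weight that a vertex gives to itself. Theorem 2 does not treat the general weighted manifolds of [11].

### Method

We start from the idea of [12], which builds on [5, 15]: treat all level sets together as a monotone median filter, and control it by concentration of empirical votes. Below the range of [12], smooth test functions no longer work because noise dominates each step. We instead construct a random family of nearly flat interfaces on which the noise cancels, and use it as a perturbed test function in the sense of Evans [6].

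The construction is a renormalisation. Its main step is a volume version of the Kac–Rice computation under statistical tilt symmetry (compare [7]). The planar exponent is the one suggested by Larkin's collective pinning heuristic [10]. We prove it optimal using stationary barriers, a strategy also used in [4]. Theorem 2 uses a sensitivity estimate in the spirit of [9].

## 2. Two criteria

Call $C\subset X$ *cohesive* if $V_C>0$ on $C$ (compare [14]). A cohesive subset of $S$, or of $X\setminus S$, stays in that phase forever. The first lemma is a form of the classical fact that majority updates decrease the cut.

**Lemma 1.** For every $g$,
$$\sum_xw_{xx}\sup_k|M^kg(x)-g(x)|\le\sum_{x,y}w_{xy}|g(x)-g(y)|.$$

*Proof.* Let $\operatorname{cut}(S)=\sum_{x\in S,y\notin S}w_{xy}$. Delete from $S$, one at a time, vertices whose current vote is nonpositive. Deleting $x$ changes the cut by $V_S(x)-w_{xx}\le-w_{xx}$, and the set that finally remains is cohesive. Do the same with $X\setminus S$. The vertices that ever change phase under $T$ therefore satisfy $\sum w_{xx}\le2\operatorname{cut}(S)$. Apply this to $S=\{g\ge c\}$ and integrate in $c$. ∎

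Since $M$ is a contraction in the supremum norm, freezing need only be checked for Lipschitz $g$. In Theorem 1 the right side above then has expectation $O(N^2r^{d+1})$. Thus the scheme freezes whenever $Nr^{d+1}\to0$. **This proves Theorem 1(a) for $d\ge3$.**

The second lemma adapts the method of [2].

**Lemma 2.** Consider deterministic weighted clouds $X_N$ that become dense, and time steps $\tau\to0$. Suppose there are $\rho_N\to0$ and integers $k_N\ge1$ with $k_N\tau\to0$ satisfying the following.

**(A)** For large $N$, if $x\in X_N$ and $S\supset X_N\cap B(x,\rho_N)$, then $V_S(x)>0$.

**(B)** Let $\varphi$ be smooth. Let $x_N\in X_N$, and let $(x_N,t_N)$ converge to a point where $\nabla\varphi\ne0$ and $\varphi_t<|\nabla\varphi|\operatorname{div}(\nabla\varphi/|\nabla\varphi|)$. Suppose that within $X_N\cap B(x_N,\rho_N)$, for $-k_N\le k<0$,
$$S_{k+1}\supset\{V_{S_k}>0\},\qquad S_k\supset\{\varphi(\cdot,t_N+k\tau)>\varphi(x_N,t_N)\}.$$
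Then $x_N\in S_0$ for large $N$.

Then, for every continuous $g$, $M^kg-u(\cdot,k\tau)\to0$ uniformly for bounded $k\tau$.

*Proof.* First we show that balls persist. Suppose a trajectory initially contains $X_N\cap B(x_*,2\rho)$, and put $\varphi=\rho^2-|x-x_*|^2-2dt$. We claim that for large $N$ it contains $\{\varphi(\cdot,t)\ge0\}$ at all steps with $t\le\rho^2/(4d)$.

Otherwise take first failures $(x_N,t_N)$ and a convergent subsequence. By (A), $\varphi(x_N,t_N)\to0$, so $\nabla\varphi\neq0$ at the limit. Extend the trajectory by $X_N$ at negative times. The hypotheses of (B) then hold, which is a contradiction.

Let $\underline u$ be the lower half-relaxed limit of $M^kg$. Persistence gives $\underline u(\cdot,0)\ge g$. By [1, Proposition 2.2], the supersolution property need only be tested where $\nabla\varphi\ne0$, or where both $\nabla\varphi=0$ and $\nabla^2\varphi=0$. Let $\underline u-\varphi$ have a strict local minimum at $(x_*,t_*)$, with $t_*>0$, and suppose the supersolution inequality fails.

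If $\nabla\varphi\ne0$, take discrete minimum points $(x_N,t_N)\to(x_*,t_*)$ along a subsequence. The strict superlevel sets of the discrete solution, at its value at $(x_N,t_N)$, contradict (B).

In the other case $\varphi_t<0$. For small $\rho$ we then have $\underline u\ge\underline u(x_*,t_*)+2c\rho^2$ on $\overline B(x_*,2\rho)$ at time $t_*-\rho^2/(8d)$, with $c>0$. Persistence gives $\underline u(x_*,t_*)\ge\underline u(x_*,t_*)+c\rho^2$, which is absurd.

The same argument for complements shows that the upper limit is a subsolution with initial value at most $g$. The comparison principle [3] finishes the proof. ∎

By passing to subsequences, it suffices to verify (A) and (B) on events whose probabilities tend to one.

## 3. Votes near a flat interface

Sections 3–6 concern Theorem 1. Put
$$D=d-1,\qquad n=Nr^d,\qquad R=1/r,$$
and measure lengths in units of $r$. Normalise $\eta$ so that $K(y)=2\eta(y,0)$ is a probability density on $\mathbb R^D$. We also write $K$ for convolution with it. Then $\mu=\frac12\int y_1^2K$.

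A *frame* is a choice of origin and orthonormal coordinates $(y,z)\in\mathbb R^D\times\mathbb R$. Within distance $R/4$ of the origin, we regard the cloud as part of a Poisson process $P$ of intensity $n$ on $\mathbb R^d$.

### Conventions

We use parameters $\lambda\to\infty$ and $\sigma$ with
$$\lambda^{-1}\le\sigma\le\lambda^{-1/2},\qquad n\ge\sigma^{-2},\qquad R\le\lambda^2,$$
and a small constant $\kappa>0$. Write $A\lesssim B$, or $A=O_*(B)$, if $|A|\le\lambda^{C\kappa}B$ for large $\lambda$, with $C$ depending only on $d$ and $\delta$. We choose $\kappa$ last, so that each fixed power saving below beats these factors.

An event is *likely* if it fails with probability at most $\exp(-c\lambda^{6D\kappa})$. An intersection of $\exp(C\lambda^{5D\kappa})$ uniformly likely events is likely. For deterministic $f$, Bernstein's inequality shows that it is likely that
$$\Big|n^{-1}\sum_Pf-\int f\Big|\lesssim\sigma\|f\|_2+\sigma^2\|f\|_\infty.\tag{1}$$

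With probability tending to one, every ball of a fixed small radius in the rescaled torus contains between $cn$ and $Cn$ points. We assume this whenever we compute votes. Let $\tilde\eta$ be $\eta$ times a smooth radial cutoff at radius $\lambda^\kappa$. Replacing $\eta$ by $\tilde\eta$ then changes $V_S/n$ by at most $\lambda^{-4}$.

### The noise

Put $F(x,s)=\operatorname{sign}(s)\tilde\eta(x,s)$. For $u:\mathbb R^D\to\mathbb R$ define
$$\xi(u)(x)=n^{-1}\sum_{(y,z)\in P}F(x-y,u(y)-z).$$
For deterministic $p$, the shear $(y,z)\mapsto(y,z-p(y))$ preserves the law of $P$. Hence the random maps $\xi(p+\cdot)$ and $\xi(\cdot)$ have the same law. The reflection $z\mapsto-z$ turns $\xi(u)$ into $-\xi(-u)$.

Call a deterministic class of functions *small* if:

- its members satisfy $|u(y)|\le\lambda^3(1+|y|^2)$;
- on each ball of radius $\lambda^{2\kappa}$ centred in $B_\lambda$, it has a $\lambda^{-4}$-net in the supremum norm of size at most $\exp(C\lambda^{5D\kappa})$.

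With $\nu=\lceil10/\kappa\rceil$, let
$$\mathcal C(\ell,A)=\{u:\|\nabla^iu\|_\infty\le A\lambda^2(\lambda^\kappa/\ell)^i\text{ for }0\le i\le\nu\}.$$
For fixed $A$, this class has a net of the above size on any ball of radius $\ell\lambda^{2\kappa}$. To see this, discretise Taylor polynomials on $O(\lambda^{4D\kappa})$ cubes of side $\ell\lambda^{-2\kappa}$. In particular $\mathcal C(1,A)$ is small.

**Lemma 3.** Let $\mathcal U$ be small, and let $\lambda^c\sigma\le\omega\le\lambda^{-c}$ with $c>0$ independent of $\kappa$. It is likely that the following hold for all $u,\tilde u\in\mathcal U$ and $|x|\le\lambda$. Norms are suprema on $B(x,\lambda^\kappa)$.

(i) $|\xi(u)(x)|\lesssim\sigma$ and $|\xi(u)(x)-\xi(\tilde u)(x)|\lesssim\sigma\|u-\tilde u\|^{1/2}+\sigma^2$.

(ii) Suppose $\|u-u(x)\|\le\omega$, and let $(x,a)$ be a vertex within $R/8$ of the origin with $a\le u(x)+\omega$. Suppose $S$ contains all vertices with $z\le u(y)$ within distance $\lambda^\kappa$ of $(x,a)$. Then either $V_S(x,a)>0$, or
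$$n^{-1}V_S(x,a)\ge Ku(x)+\xi(u)(x)-a-O_*(\omega^3+\sigma\omega).$$

*Proof.* First fix $u,\tilde u,x,a$. The function $F$ is odd in $s$, and smooth apart from its jump at $s=0$. So the summands in (i) have integral zero, and their difference has squared $L^2$ norm $O_*(\|u-\tilde u\|)$. Thus (1) gives (i).

If $\|u-a\|\le3\omega$, apply (1) to
$$f(y,z)=\operatorname{sign}(u(y)-z)\,[\tilde\eta(x-y,a-z)-\tilde\eta(x-y,u(y)-z)].$$
Both of its norms are $O_*(\omega)$. Since $\tilde\eta$ is even in its last variable,
$$\int f=2\int\!\!\int_0^{u(y)-a}\tilde\eta(x-y,t)\,dt\,dy=Ku(x)-a+O_*(\omega^3).$$
This gives the inequality in (ii) when $a\ge u(x)-2\omega$.

For uniformity, take $\lambda^{-4}$-nets in $u,\tilde u,x,a$. Passing to a net point changes each summand by $O(\lambda^{-4})$, except at points within $\lambda^{-4}$ of the graph of a net function. By (1), the latter points contribute $O_*(\sigma^2)$.

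Finally, suppose $a<u(x)-2\omega$. Then $S$ locally contains the half-space $z\le a+\omega$. The estimate just proved, applied to constant functions, gives $V_S/n\ge\omega-O_*(\sigma+\omega^3)>0$. ∎

## 4. A family of interfaces on which the noise cancels

Assume $Nr^{\alpha+\delta}\ge1$, where we may take $\delta\le1/10$. Let $\beta=1/2$ if $d=2$ and $\beta=1$ otherwise. Then $n\ge R^{2-\beta+\delta}$. Set
$$\lambda=R,\quad\sigma=R^{-(2-\beta+\delta)/2},\quad L=\sqrt R,\quad J=\lceil2(D+2)/\delta\rceil,\quad b=L^{1/J}.$$
For $0\le j\le J$ define the lengths $\ell_j=b^j$ and noise levels $\sigma_j=\sigma\ell_j^{-\beta}$. Also put
$$\varepsilon=\sigma_J=R^{-1-\delta/2},\qquad\zeta=b^2R\varepsilon.$$
These definitions give
$$\sigma_j\ell_j\le\varepsilon L,\qquad\ell_{j+1}^2\sigma_j^2\le\zeta\varepsilon,\qquad\zeta b^D\le R^{-\delta/4},\qquad\max(b^{-D/2},\zeta)\,\sigma_j\le\sigma_{j+1}.\tag2$$
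Write $\mathcal C_j=\mathcal C(\ell_j,J+1-j)$ and $\varrho_j=\ell_j\lambda^{2\kappa}$.

**Proposition 4.** It is likely that there are functions $w_a$, $|a|\le R$, with $a+w_a\in\mathcal C_0$, such that on $B_{3L}$
$$|w_a|+L|\nabla w_a|\lesssim\zeta,\qquad|w_a-w_{a'}|\lesssim\zeta|a-a'|,\qquad|(K-1)w_a+\xi(a+w_a)|\lesssim\varepsilon.$$

### 4.1 The renormalised noise

Let $I_j$ be interpolation on the grid of mesh $\ell_j\lambda^{-\kappa}$, obtained by gluing tensor Lagrange interpolants of order $\nu$ with a smooth partition of unity. It is local, preserves grid values, and satisfies
$$\|\nabla^iI_jf\|\le C(\lambda^\kappa/\ell_j)^i\|f\|,\qquad\|I_jf-f\|\le C(\ell_j\lambda^{-\kappa})^\nu\|\nabla^\nu f\|.$$

With $k=\lceil\ell_{j+1}^2\rceil$, let $A_j$ and $G_j$ be $K^k$ and $\sum_{i<k}K^i$, with their kernels truncated at radius $\ell_{j+1}\lambda^\kappa$. We use the standard random walk bounds
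$$\|K^k\|_\infty\le Ck^{-D/2},\qquad\|\nabla^\nu K^k\|_1\le Ck^{-\nu/2}.$$
The truncated mass is smaller than any power of $\lambda^{-1}$, because $K$ has all moments. Therefore
$$(1-K)G_jf=f-I_{j+1}A_jf+O(\lambda^{-4}\|f\|_\infty).\tag3$$

Let $\xi_0(p)$ be $I_0$ applied to $\xi(p)$ clipped to $[-1,1]$. Given $\xi_j$, define
$$g^0=0,\qquad g^{i+1}=\xi_j(p+G_jg^i),\qquad g_j(p)=g^{i_0},\qquad\xi_{j+1}(p)=I_{j+1}A_jg_j(p),$$
where $i_0=\lceil16/\delta\rceil+1$. The following facts are immediate by induction.

- The functions $\xi_j(p)$ and $g_j(p)$ are bounded by a constant and lie in the range of $I_j$.
- If $p\in\mathcal C_{j+1}$ and the grid values $c$ are bounded by a constant, then $p+G_jI_jc\in\mathcal C_j$.
- The value $\xi_j(p)(x)$ depends only on $p$ and $P$ over $B(x,\varrho_j)$. The corresponding range for $g_j$ is $O(\ell_{j+1}\lambda^\kappa)=o(\varrho_{j+1})$.
- The map $\xi_j$ has the shear and reflection symmetries of $\xi$. In particular, $\mathbb E\,\xi_j(p)=0$ for deterministic $p$.

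**Lemma 5.** It is likely that for all $j\le J$, all $p,\tilde p\in\mathcal C_j$ and all $|x|\le2^{-j-1}R$,
$$|\xi_j(p)(x)|\lesssim\sigma_j,\qquad|\xi_j(p)(x)-\xi_j(\tilde p)(x)|\lesssim\sigma_j\|p-\tilde p\|_{L^\infty(B(x,\varrho_j))}^{1/2}+\varepsilon.\tag4$$

*Proof.* Lemma 3 gives the case $j=0$, since $\sigma^2\le\varepsilon$. Assume (4) at level $j$. It suffices to estimate $A_jg_j$ at each relevant point $x_0$ of the next grid. For $p,\tilde p\in\mathcal C_{j+1}$, let $\Delta$ be their distance on $B(x_0,\varrho_{j+1}/2)$.

*Step 1: contraction.* For arguments in $\mathcal C_j$, (4) and (2) give, in local supremum norms,
$$|\xi_j(p+G_jf)-\xi_j(p+G_jf')|\lesssim(\zeta\varepsilon\|f-f'\|)^{1/2}+\varepsilon\lesssim\zeta\|f-f'\|+\varepsilon.\tag5$$
Thus the iteration contracts by a factor $R^{-\delta/8}$, up to errors $O_*(\varepsilon)$. On $B(x_0,\varrho_{j+1}/4)$ we obtain
$$|g_j(p)-\xi_j(p+G_jg_j(p))|\lesssim\varepsilon,\qquad|g_j(p)-g_j(\tilde p)|\lesssim\sigma_j\Delta^{1/2}+\varepsilon.\tag6$$
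These bounds are uniform over the class. By the second bound and the net for $\mathcal C_{j+1}$, it now suffices to treat a fixed deterministic pair $p,\tilde p$.

*Step 2: averaging at a deterministic interface.* Let $Z$ be the set of level-$j$ grid points in $B(x_0,\varrho_{j+1}/8)$. Then $|Z|\lesssim b^D$. For $c\in\mathbb R^Z$, extended by zero, put
$$\Phi(c)=\xi_j(p+G_jI_jc)|_Z,\qquad Y(c)=A_j\big[\xi_j(\tilde p+G_jI_jc)-\xi_j(p+G_jI_jc)\big](x_0).$$

Split the integral defining $Y(0)$ into $O_*(b^D)$ cubes of side $2\varrho_j$. The contributions are centred and bounded, and fall into $2^D$ families of independent variables. By (4), it is likely that each is $O_*(b^{-D}(\sigma_j\Delta^{1/2}+\varepsilon))$. Truncation at this level changes the means negligibly. Hoeffding's inequality therefore shows that $|Y(0)|\le y_0$ is likely, for a deterministic
$$y_0\lesssim b^{-D/2}(\sigma_j\Delta^{1/2}+\varepsilon)\le\sigma_{j+1}\Delta^{1/2}+\varepsilon.$$

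*Step 3: transfer to the random interface.* Let $c^*=\Phi^{i_0}(0)$ and $t=\varepsilon/\zeta\le1$. As in Step 1, $\|c^*-\Phi(c^*)\|_\infty\lesssim\varepsilon$. By (5) and (2), every $c$ in the cube $\|c-c^*\|_\infty\le t$ satisfies
$$\|c-\Phi(c)\|_\infty\le t+O_*(\varepsilon)\le t':=t(1+1/|Z|).$$
For each fixed $c$, shear symmetry says that $(\Phi(c),Y(c))$ has the law of $(\Phi(0),Y(0))$. By Fubini's theorem,
$$\mathbb E\operatorname{Leb}\{c:\|c-\Phi(c)\|_\infty\le t',\ |Y(c)|>y_0\}=(2t')^{|Z|}\,\mathbb P(|Y(0)|>y_0).$$
Since $(t'/t)^{|Z|}\le e$, Markov's inequality makes it likely that this set has volume less than $(2t)^{|Z|}$. In that case some $c$ in the cube has $|Y(c)|\le y_0$. By (5), $|Y(c^*)|\le y_0+O_*(\varepsilon)$.

*Step 4: conclusion.* By locality, $I_jc^*=g_j(p)$ on $B(x_0,\varrho_{j+1}/16)$. Hence (5) and (6) give
$$A_j[g_j(\tilde p)-g_j(p)](x_0)=Y(c^*)+O_*(\zeta\sigma_j\Delta^{1/2}+\varepsilon)=O_*(\sigma_{j+1}\Delta^{1/2}+\varepsilon).$$
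This is the second estimate at level $j+1$. For the first, repeat Steps 2–4 with $Y(c)=A_j\xi_j(p+G_jI_jc)(x_0)$ and use $\varepsilon\le\sigma_{j+1}$.

The number of levels does not depend on $\kappa$, so the accumulated losses are still of the form $\lambda^{C\kappa}$. ∎

### 4.2 Proof of Proposition 4

Put $p_J(a)=a$ and work downwards in $j$. At the nodes $a\in(\ell_j^2/R)\mathbb Z$ set
$$v_j(a)=G_jg_j(p_{j+1}(a)).$$
Interpolate linearly in $a$, and let $p_j(a)=p_{j+1}(a)+v_j(a)\in\mathcal C_j$. We work on a ball of radius $R^{2/3}$, shrinking it by $O_*(L)$ at each level.

By (4), (2) and the derivative bound for $I_j$,
$$|v_j|\lesssim\ell_{j+1}^2\sigma_j\le\zeta\ell_j/L,\qquad|\nabla v_j|\lesssim\zeta/L.$$

Suppose inductively that $p_{j+1}$ is $2$-Lipschitz in $a$. Since $\sigma_j(\ell_j^2/R)^{1/2}\le\varepsilon$, (6) shows that $v_j$ changes between adjacent nodes by
$$O_*(\ell_{j+1}^2\varepsilon)=O_*(\zeta\ell_j^2/R).$$
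So $v_j$ is $O_*(\zeta)$-Lipschitz in $a$. As $J$ is fixed, this continues the induction.

At the nodes, (3) and (6) give
$$(1-K)v_j(a)=\xi_j(p_j(a))-\xi_{j+1}(p_{j+1}(a))+O_*(\varepsilon).$$
The identity persists between nodes, because by (4) both terms on the right vary there by $O_*(\varepsilon)$.

Put $w_a=\sum_jv_j(a)$ and sum over $j$. The last term satisfies $|\xi_J(a)|\lesssim\varepsilon$. For the first, $\xi_0(p)=\xi(p)+O(\lambda^{-4})$ for $p\in\mathcal C_0$, because clipping is inactive and the $\nu$-th derivatives of $\xi(p)$ are $O_*(1)$ by counting points. ∎

## 5. Proof of Theorem 1(b)

Take $r^3$-nets of frames, and of symmetric $D\times D$ matrices $A$ with $|A|\le\log R$. For each choice put $q(y)=y\cdot Ay/(2R)$. Apply Proposition 4 to $P$ sheared by $q$, and apply Lemma 3 to $q+\mathcal C_0$ with $\omega=R^{-1/2+\delta/4}$. There are polynomially many choices, so all conclusions hold together with probability tending to one. Note that $O_*(\omega^3+\sigma\omega)=o(1/R)$.

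We verify Lemma 2 with $\tau=\mu r^2$, $k_N=\lfloor R\rfloor$ and $\rho_N=r^{1/3}$. Condition (A) follows from the bounds on point counts.

For (B), choose a net frame whose origin approximates $x_N$ and whose $z$-axis approximates the direction of $-\nabla\varphi$. At $(x_N,t_N)$ let
$$A_*=\nabla^2_{yy}\varphi/|\nabla\varphi|,\qquad c_*=\varphi_t/|\nabla\varphi|.$$
Then $\operatorname{tr}A_*-c_*$ is bounded below by a positive constant. For $|y|\le2L$, $|z|\le2\lambda^\kappa$ and $|k|\le R$, Taylor's formula gives
$$\frac{\varphi(\cdot,t_N+k\tau)-\varphi(x_N,t_N)}{r|\nabla\varphi(x_N,t_N)|}=q_k(y)-z+o(1),\qquad q_k(y)=\frac{\frac12y\cdot A_*y+\mu c_*k}{R}.\tag7$$

Fix a small $\theta>0$, and choose $A$ in the net nearest to $A_*-8\theta I$. Define
$$a_k=\theta+(\mu c_*+4\theta)k/R,\qquad u_k=q+a_k+w_{a_k}.$$
Then
$$u_k=q_k+\theta-4\theta(|y|^2-k)/R+o(1).\tag8$$
Since $Kq-q=\mu\operatorname{tr}A/R$, Proposition 4 gives
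$$Ku_k+\xi(u_k)-u_{k+1}=\frac{\mu(\operatorname{tr}A_*-c_*)-(8D\mu+4)\theta+o(1)}{R}\ge\frac\theta R.\tag9$$

We claim that for $-k_N\le k<0$ the set $S_k$ contains all vertices with $|y|\le2L$ and $-2\lambda^\kappa\le z\le u_k(y)$. If $k=-k_N$, or $|y|\ge L$, or $z\le-\lambda^\kappa$, this follows from (7), (8) and the hypothesis of (B). Every other such vertex has a positive vote at step $k-1$, by induction, Lemma 3(ii) and (9). The oscillation condition in Lemma 3 holds because $|\nabla u_k|=O(1/L)$.

The vertex $x_N$ has coordinates $o(1)$, whereas $u_0=\theta+o(1)$ there. The same argument therefore gives $x_N\in S_0$. This verifies (B). ∎

## 6. Freezing in the plane

Let $d=2$ and $Nr^{7/2}\to0$, that is, $R/n^{2/3}\to\infty$. If $R\ge n^2$, then $Nr^3=n/R\to0$ and Lemma 1 applies. By passing to subsequences we may therefore assume $R\le n^2$. We use Section 3 with
$$\lambda=n,\qquad\sigma=n^{-1/2},$$
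and now put $\ell=\lfloor n^{1/3}\rfloor$ and $L=\lfloor n^{2/5}\rfloor$. We construct stationary caps with curvature of order $n^{-2/3}$.

### 6.1 A shooting construction

Let $f(s)=\mu^{-1}\int F(x,s)\,dx$. This function is odd, bounded and rapidly decreasing, uniformly in $n$. It has a nonzero $L^2$ limit. Starting from $p_0=0$, define affine functions by
$$p_{i+1}(x)=p_i(x)-\frac1n\sum_{\substack{(y,z)\in P\\ i\le y<i+1}}f(p_i(y)-z)(x-y)+c_i(x-i-1).$$

In each block of $2\ell$ steps, try two runs. In the first, all $c_i$ vanish. In the second, $c_i=A\ell^{-2}$ for the first $\ell$ steps and $c_i=0$ afterwards, where $A$ is a large constant. Keep the run with the smaller final slope.

In either run, $p_i$ is determined by the points to the left of $i$. So the next strip, sheared by $p_i$, is a fresh Poisson process. By shear symmetry, the retained slope increments of successive blocks are i.i.d. Write their mean as $-2\ell\gamma$.

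**Lemma 6.** For sufficiently large $A$, we have $\gamma\asymp n^{-2/3}$.

*Proof.* In the first block let $\Delta_i$ be the second run minus the first, and put $m_i=\ell\Delta_i'$. The first run has centred slope, so
$$2\ell^2\gamma=\mathbb E(m_{2\ell})_-.$$
The process $m_i-A\min(i/\ell,1)$ is a martingale. Its increments have conditional variance
$$\frac{\ell^2}n\int_i^{i+1}\|f(\cdot+\Delta_i(y))-f\|_2^2\,dy.$$
This is at most $C/\ell$, which gives the upper bound on $\gamma$. It is at least $c/\ell$ when $\Delta_i\ge1$ on $[i,i+1]$.

Each height jump $\Delta_{i+1}(i+1)-\Delta_i(i+1)$ is $O(\sigma)$ in $L^2$. Since $\ell\sigma\to0$, their total absolute size is $o(1)$ in probability. For large $A$, Doob's inequality now shows that, with probability at least $1/2$,
$$0\le m_\ell\le2A,\qquad\Delta_\ell(\ell)\ge3.$$
Condition on such a history. Let $\mathsf t$ be the first $i\ge\ell$ at which either $m_i\le-1$, or $\Delta_i<1$ somewhere on $[i,i+1]$. Up to time $2\ell$, the second alternative can occur first only if the height jumps total at least $1/2$. This has probability $o(1)$.

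For fixed $t$, the Poisson exponential formula shows that the conditional log-Laplace transform of an increment is $(t^2/2+o(1))$ times its variance. Hence
$$\exp\big(-tm_i-ct^2(i-\ell)/(4\ell)\big),$$
stopped at $\mathsf t\wedge2\ell$, is a submartingale with second moment at most $C_t^2$. By Cauchy–Schwarz,
$$e^{-2At}\le e^{t-ct^2/4}+C_t\,\mathbb P(\mathsf t\le2\ell)^{1/2}.$$
Taking $t$ large shows that $m_i$ reaches $(-\infty,-1]$ by time $2\ell$ with probability bounded below. Since $(m_i)_-$ is a submartingale after time $\ell$, we get $\mathbb E(m_{2\ell})_-\ge c'>0$. ∎

### 6.2 A stationary cap

Put $p=p_i$ on $[i,i+1)$ for $0\le i<4L$, and $p=0$ elsewhere. Apply (1) to both runs in each block. It is likely that the slope varies by $O_*(1/\ell)$ within each block, and that each height jump is $O_*(\sigma)$. Truncation and Hoeffding's inequality over the blocks give $p_i'=-\gamma i+O_*(\sigma\sqrt L)$. Therefore
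$$p(x)=-\gamma x^2/2+o(\gamma L^2)\qquad\text{on }[0,4L).\tag{10}$$

We next smooth $p$. Define $e(\cdot,s)$ by its Fourier transform,
$$\hat e(k,s)=\frac{k^2\hat F(k,s)}{1-\hat K(k)}.$$
Here $1-\hat K(k)=\mu k^2+O(k^4)$, and it is positive for $k\ne0$. So $e$ is even and Schwartz in $x$, with integral $f(s)$. It is also odd and rapidly decreasing in $s$. All these bounds are uniform in $n$. Put
$$E(x,s)=-\int(x-t)_+e(t,s)\,dt.$$
Then $(1-K)E(\cdot,s)=F(\cdot,s)$, and $E(x,s)+f(s)x_+$ decreases rapidly in both variables.

Choose a smooth convex $\psi$ equal to $x_+$ outside $[-1,1]$, and set
$$w(x)=\frac1n\sum_{\substack{(y,z)\in P\\0\le y<4L}}E(x-y,p(y)-z)+\sum_{0\le i<4L}c_i\psi(x-i-1).$$
Since $c_i\ge0$ and $K\psi\ge\psi$, we have $(K-1)w+\xi(p)\ge0$ on $[L/2,7L/2]$.

The contribution of strip $i$ to $w(x)-p(x)$ is the sum over that strip of
$$n^{-1}\big[E(x-y,s)+f(s)(x-y)1_{x\ge i+1}\big],\qquad s=p(y)-z.$$
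The summand is odd in $s$. Apply (1) to both runs and to a fine grid of $x$. It is likely that these contributions are $O_*(\sigma(1+|x-i|)^{-2})$. The terms involving $c_i$ contribute $O(\ell^{-2})$. Thus $|w-p|\lesssim\sigma$ on $[0,4L)$.

Point counts show that the derivatives of $w$ up to order $\nu$ are $O_*(L(L+|x|))$, and $p$ is piecewise affine. So both lie in a fixed small class, and Lemma 3(i) gives
$$(K-1)w+\xi(w)\ge-O_*(n^{-3/4}).$$

Now perform this construction on $P$ sheared by $q(x)=\gamma x^2/2-\gamma(x-2L)^2/4$. Put $u=q+w$ and $H_0=\gamma L^2\asymp n^{2/15}$, and move the origin to $x=2L$. By (10), it is likely that for $|y|\le L$,
$$u(y)=-\gamma y^2/4+o(H_0),\qquad Ku+\xi(u)-u\ge\mu\gamma/4.\tag{11}$$
The oscillation of $u$ on intervals of radius $\lambda^\kappa$ is $O_*(\gamma L)=O_*(n^{-4/15})$. So Lemma 3(ii) applies with $\omega=n^{-1/4}$, and its error is $O_*(n^{-3/4})=o(\gamma)$.

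### 6.3 Proof of Theorem 1(a) for $d=2$

Fix a disc of small macroscopic radius $\rho$, so of radius $\rho R$ in our units. Place tangent frames along its boundary at spacing about $1$, with $z$ pointing outwards. With probability tending to one, (11) and Lemma 3 hold in all these frames.

Let $U$ be the union of the concentric disc of radius $\rho R-H_0/2$ and all the caps
$$\{|y|\le L,\ -H_0\le z\le u(y)\}.$$
Because $\gamma R\to\infty$, the signed distance to the circle equals $z+o(H_0)$ on each cap. Thus $U$ contains every point at depth at least $H_0/16$ inside the circle.

A vertex at depth at least $H_0/8$ has its whole $\lambda^\kappa$-neighbourhood in $U$, so its vote is positive. Any other vertex of $U$ lies in a cap with $z\ge-H_0/8-o(H_0)$. By (11), it satisfies $|y|\le(2^{-1/2}+o(1))L$. The cap therefore contains the subgraph of $u$ near that vertex, and Lemma 3(ii) with (11) makes its vote positive. Hence $U\cap X$ is cohesive.

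This cohesive set lies between the concentric macroscopic discs of radii $\rho/2$ and $2\rho$. On the smaller disc, $M^kg$ therefore stays between the minimum and maximum of $g$ on the larger disc, for all $k$. Cover the torus by finitely many of the smaller discs, and then let $\rho\to0$. ∎

## 7. Proof of Theorem 2

Again use units of $r$, with $n=Nr^d$ and $R=1/r$. Put
$$\Lambda=\log N,\qquad m=h/r^2\le N,\qquad s=\sqrt h,\qquad P_t=e^{t(Q-I)}.$$
Partition the torus into cubes of side $\vartheta\asymp\Lambda^{-3}$. Call a cloud *regular* if each cube contains $n\vartheta^d(1\pm\vartheta)$ points. For large $C_d$, except with probability $e^{-\Lambda^4}$, the cloud is regular and remains so after $3\Lambda^4$ insertions or deletions. In a regular cloud $\deg x\asymp n$.

**Part (a).** We have $w_{xx}\ge e^{-m}\deg x$. For Lipschitz $g$, the spectral inequality $I-P_m\le m(I-Q)$ gives
$$\sum_{x,y}w_{xy}|g(x)-g(y)|^2\le m\sum_{x,y}W_{xy}|g(x)-g(y)|^2\le ChnN.$$
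By Lemma 1 and Cauchy–Schwarz, the mean total displacement is at most $Ce^m\sqrt h$. This proves (a).

For (b), the assumptions say that $e^{-m}=o(s)$ and $s\ge\Lambda^{C_d}(nm)^{-1/2}$.

### Step 1: estimates on regular clouds

Divide each cube into cells of equal volume, one for each of its points. Regard functions on the cloud as constant on cells. Then $u_t=P_tu_0$ solves
$$\pi(x)\partial_tu(x)=\int a(x,y)(u(y)-u(x))\,dy,\qquad\pi(x)=\int a(x,y)\,dy,$$
where $a$ is the edge weight divided by $n^2$ and by the two cell volumes. The kernel $a$ is symmetric and has range at most $2$. Monotonicity of $\eta$ gives
$$\int\sup_x|a(x,x+z)-\eta(z)|\,dz\le C\vartheta.$$
In particular, $|\pi-1|\le C\vartheta$.

Write $[u]=\sup_{|x-y|\le2}|u(x)-u(y)|$, and let $\bar P_t$ be the semigroup with generator $u\mapsto\eta*u-u$. We claim that for $\|u_0\|_\infty\le1$ and $t\le m$,
$$\|\partial_tu_t\|_\infty\le\frac{C\Lambda}{1+t},\qquad[u_t]\le\frac C{\sqrt{1+t}},\qquad\|u_t-\bar P_tu_0\|_\infty\le C\vartheta\Lambda^2.\tag{12}$$

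A symmetric Markov semigroup is analytic and contractive on $L^q$, $q\ge2$, in the sector $|\arg t|<\pi/q$ [17, Chapter III]. By Cauchy's formula, $\|\partial_tP_t\|_{q\to q}\le Cq/t$. For $q=\Lambda$, the $L^q$ norm under the stationary law is comparable to the supremum norm. This proves the first bound.

For the other two, symmetry of $a$ gives
$$\partial_tu-(\eta*u-u)=(1-\pi)\partial_tu+\tfrac12\int\big(j_z-j_z(\cdot-z)\big)\,dz,$$
where $j_z(x)=(a(x,x+z)-\eta(z))(u(x+z)-u(x))$. The standard coupling bound for compound Poisson processes [16] says that first differences of $\bar P_t$ over bounded distances have $L^\infty$ operator norm at most $C(1+t)^{-1/2}$. By the semigroup property, second differences have norm at most $C(1+t)^{-1}$. Duhamel's formula yields
$$[u_t]\le\frac C{\sqrt{1+t}}+C\vartheta\int_0^t\Big(\frac{\Lambda}{(1+t')\sqrt{1+t-t'}}+\frac{[u_{t'}]}{1+t-t'}\Big)dt'.$$
So $B=\sup_{t\le m}\sqrt{1+t}\,[u_t]$ satisfies $B\le C+C\vartheta\Lambda^2+C\vartheta\Lambda B$. This proves the second bound. Duhamel's formula without the extra difference then gives the third.

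We record two consequences. First, the third bound shows that the walk $\mathsf X$ generated by $Q-I$ is within $C\sqrt{1+t}$ of any starting point with probability at least $3/4$, at each time up to $t$. Ottaviani's inequality and the strong Markov property give
$$\mathbb P_x\Big(\sup_{t'\le t}|\mathsf X_{t'}-x|>A\sqrt{1+t}\Big)\le Ce^{-cA}.\tag{13}$$

Second, apply $\|f\|_\infty\le C(\rho^{-d}\|f\|_1+\rho[f])$ with $\rho=c\sqrt t\ge1$ and $c$ small. By (12),
$$\|P_{2t}f\|_\infty\le Ct^{-d/2}\|f\|_1+2^{-d}\|P_tf\|_\infty.$$
Iteration gives $\|P_tf\|_\infty\le C(1+t)^{-d/2}(\|f\|_1+\|f\|_\infty)$.

For a vertex $o$, put $k_t(x)=n^2P_t(o,x)/\deg x$. Using reversibility and $P_t=e^{-t}I+\int_0^te^{t'-t}P_{t'}Q\,dt'$, we obtain
$$k_t=\frac{n^2e^{-t}}{\deg o}1_o+k_t^0,\qquad k_t^0\le C(1+t)^{-d/2},\qquad[k^0_t]\le C(1+t)^{-(d+1)/2}.\tag{14}$$

### Step 2: concentration

Add a vertex $o$ at the origin. Fix a deterministic set $E$, and let $\Psi=P_m1_E(o)$. We estimate the effect of inserting a point $y$ when both clouds are regular.

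Let $u_t=P_t1_E$ on the old cloud. Extend it to $y$ by its value at another point of the same cube. Let $k_t$ refer to the new cloud. By Duhamel's formula, the change in $\Psi$ is an initial term of size at most $Ck_m(y)/n$, plus
$$\int_0^mn^{-2}\sum_xW_{xy}\Big[(k_t(x)-k_t(y))(u(y)-u(x))-k_t(x)\dot u(x)-k_t(y)\dot u(y)\Big]dt.$$
Here $u$ and its time derivative $\dot u$ are evaluated at time $m-t$. By (12) and (14), the integrand is bounded by
$$\frac{C\Lambda}n\Big((1+t)^{-\frac{d+1}2}(1+m-t)^{-\frac12}+(1+t)^{-\frac d2}(1+m-t)^{-1}\Big).$$
By (13), it is at most $N^{-100}$ unless $|y|\le\Lambda^2\sqrt{1+t}$. Since $d\ge2$, Minkowski's inequality shows that the resulting deterministic bound, including the initial term, has $L^2(dy)$ norm at most $\Lambda^Cn^{-1}m^{-1/2}$.

Partition the torus into cubes of volume comparable to $1/n$, and let $\Psi^{(i)}$ result from resampling cube $i$. Except with probability $Ce^{-\Lambda^4}$, resampling takes at most $2\Lambda^4$ insertions and deletions through regular clouds. Burkholder's inequality with $q=\Lambda$ gives
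$$\|\Psi-\mathbb E\Psi\|_q\le Cq\Big(\sum_i\|\Psi-\Psi^{(i)}\|_q^2\Big)^{1/2}\le\Lambda^C(nm)^{-1/2}.$$
The exponent $C$ does not depend on $C_d$. For $C_d\ge C+2$, Markov's inequality gives
$$\mathbb P\big(|\Psi-\mathbb E\Psi|>s/\Lambda\big)\le\Lambda^{-\Lambda}.\tag{15}$$

### Step 3: the mean

In a frame at $o$, write positions as $\sqrt m\,(y,z)$. Take
$$E=\{|(y,z)|\le s^{-1/10},\ z\le s(\tfrac12y\cdot Ay-c)\},$$
with $A$ and $c$ bounded.

Consider the law of $\mathsf X_m/\sqrt m$, killed on leaving the ball of radius $R/4$, and averaged over the cloud. This law is exactly rotation invariant. The killed mass, the atom at the origin and the mass outside radius $s^{-1/10}$ are all $o(s)$, by (13) and (14). Irregular clouds also contribute $o(s)$. By (12) and the central limit theorem, the law converges to the Gaussian with covariance $2\mu'I$.

On a sphere of radius $\rho$, the region $z\le s(\frac12y\cdot Ay-c)$ differs from a hemisphere by a thin equatorial band. Its relative area is $\frac12+s\psi_s(\rho)$, where
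$$|\psi_s(\rho)|\le C(\rho+\rho^{-1}),\qquad\psi_s(\rho)\to c_d\Big(\frac{\rho\operatorname{tr}A}{2(d-1)}-\frac c\rho\Big)$$
locally uniformly in $\rho>0$, with $c_d>0$.

On regular clouds, (13) gives exponential tails, and (14) gives the averaged law a bounded density apart from its atom. Since $d\ge2$, the function $\rho+\rho^{-1}$ is uniformly integrable under this part of the law. For the limiting Gaussian, $\mathbb E\rho=2\mu'(d-1)\mathbb E\rho^{-1}$. Therefore, for a constant $c'>0$,
$$\mathbb E\Psi=\tfrac12+c's(\mu'\operatorname{tr}A-c)+o(s).\tag{16}$$

### Step 4: conclusion

Take $s^3$-nets of rotations and of pairs $(A,c)$ bounded by $1/s$. They have size $N^{O(1)}$. By (15) and the Mecke formula, with probability tending to one we have $|\Psi-\mathbb E\Psi|\le s/\Lambda$ at every vertex and for every net element.

Apply Lemma 2 with $\tau=\mu'h$, $k_N=1$ and $\rho_N=s^{4/5}$. Condition (A) follows from (13).

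In (B), define $A_*$ and $c_*$ as in Section 5, and fix a small $\theta>0$. By Taylor's formula, $S_{-1}$ contains the vertices of the net set $E$ whose parameters are nearest to $(A_*,\mu'c_*+\theta)$. Since $\operatorname{tr}A_*-c_*$ is bounded below by a positive constant, (16) gives $H1_{S_{-1}}(x_N)>1/2$. Hence $x_N\in S_0$, which proves (b). ∎

The exceptional probabilities in this section are smaller than any power of $N^{-1}$. Conditioning on $|X|=N$ therefore proves Theorem 2 for $N$ independent uniform points as well.
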